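\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\LL}{\mathcal L}
\newcommand{\tf}{\mathfrak t}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\sumchi}{\sideset{}{^*}\sum_{\chi(f)}}
\newcommand{\suma}{\sideset{}{'}\sum_{a(r)}}
\title{The variance of the $k$-fold divisor function with sharp cut-offs: the full range for $k=3$ and $k=4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the unsmoothed variance of $d_k(n)$, $n\le x$, in progressions to moduli $q\le Q$. For $k=3$ and $k=4$ we prove unconditionally the asymptotic formula predicted by Keating, Rodgers, Roditty-Gershon and Rudnick, throughout the range $x^{1/k+\epsilon}\le Q\le x$. For every $k\ge3$ we improve the power saving in Parry's Montgomery-Hooley theorem. For $k\ge5$, on GRH, we obtain the predicted formula for $Q\ge x^{1/2}$ and for $x^{1/k+\epsilon}\le Q\le x^{1/(k-2)}$. The main tool is a large sieve for fractions which loses only one logarithm.
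\end{abstract}

\section{-\hspace{5mm}Introduction}

For $k\ge2$ let $d_k(n)$ count the ordered factorisations of $n$ into $k$ positive integers. Its sum over a residue class has the natural main term
\[ \frac{xf_x(q,a)}q=\Res_{s=1}\ \frac{x^s}s\sum_{n\equiv a(q)}\frac{d_k(n)}{n^s}. \]
For a single class the error is understood only when $q$ is fairly small, so one turns to the variance
\[ V(x,Q)=\sum_{q\le Q}\sum_{a=1}^q\Bigg|\sum_{\substack{n\le x\\ n\equiv a(q)}}d_k(n)-\frac{xf_x(q,a)}q\Bigg|^2. \]
Its expected size comes from the function field work of Keating, Rodgers, Roditty-Gershon and Rudnick \cite{krrr}; see also \cite{rs}. Summed over the moduli and over all classes, the prediction is
\begin{equation}\label{conj}
V(x,Q)\sim a_k\gamma_k(c)\,xQ(\log Q)^{k^2-1},\qquad c=\frac{\log x}{\log Q}\in(0,k).
\end{equation}
Here $a_k=\prod_p(1-1/p)^{k^2}\sum_{j\ge0}d_k(p^j)^2p^{-j}$ and
\[ \gamma_k(c)=\frac1{k!\,(1!\,2!\cdots(k-1)!)^2}\int_{[0,1]^k}\delta(c-u_1-\dots-u_k)\prod_{i<j}(u_i-u_j)^2\,d\mathbf u. \]
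The function $\gamma_k$ is Lipschitz, positive on $(0,k)$ and zero elsewhere. It satisfies $\gamma_k(c)=\gamma_k(k-c)$, and equals $c^{k^2-1}/(k^2-1)!$ on $[0,1]$.

The case $k=2$ is well understood \cite{lz,pv}. For general $k$, Rodgers and Soundararajan \cite{rs} proved a version of \eqref{conj} for reduced classes, with smooth weights on both $n$ and $q$. Their range is $Q\ge x^{k/(k+2)+\epsilon}$, or $Q\ge x^{1/2+\epsilon}$ on GRH, and they posed the problem of removing the weights. Sun and Zhang \cite{sz} have an automorphic analogue, and Nguyen \cite{n1} treated the smoothed problem for $k-1<c<k$. The closest smooth results that reach $c=2$ are the sixth and eighth moments of Dirichlet $L$-functions in \cite{cis,clmr}. With sharp cut-offs, Nguyen \cite{n2} dealt with $k=3$, $Q=x$. Parry \cite{parry} then gave a formula for all $k$, with an error term $x^{2-4/(6k-3)+\epsilon}$ when $k\geq3$. This is an asymptotic for $Q\ge x^{11/15+\epsilon}$ when $k=3$, and for $Q\ge x^{17/21+\epsilon}$ when $k=4$.

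Our first theorem involves three exponents. Let
\[ \theta=\max\Big(\frac12,\frac{k-1}{k+2}\Big), \]
and let $\mathfrak c\in(1/2,1)$ satisfy $(1-\mathfrak c)k(k-2)<9/2$. Let $\mathfrak d\in(0,1)$ be such that
\begin{equation}\label{square}
\sum_{n\le x}d_k(n)^2=xP_0(\log x)+O(x^{1-\mathfrak d+\epsilon}),
\end{equation}
where $P_0$ is a polynomial with leading term $a_k(\log x)^{k^2-1}/(k^2-1)!$. Perron's formula, with the fourth moment and the Weyl bound for $\zeta$, allows $\mathfrak d=3/(k^2+2)$. For $k\ge5$ we may instead use any $\theta\in[1/2,1)$ for which
\begin{equation}\label{lind}
L(s,\chi)\ll_\epsilon (q|s|)^\epsilon\qquad\text{for all }\chi\bmod q,\quad \Re s\ge\theta,\quad |s-1|\ge\tfrac12(1-\theta),
\end{equation}
together with any $\mathfrak c\in(\theta,1)$ and $\mathfrak d=1-\theta$.

\begin{theorem}\label{t1}
There is a polynomial $P$ of degree $k^2-1$ such that for $1\le Q\le x$
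\[ V(x,Q)=xQP(\log x,\log Q)+O_{k,\mathfrak c,\epsilon}\Big(Q^2\Big(\frac xQ\Big)^{\mathfrak c}(\log x)^{2k-2}+x^{1+\theta+\epsilon}+Qx^{1-\mathfrak d+\epsilon}\Big). \]
For $1\le c\le2$ we have $P(cL,L)=a_k\gamma_k(c)L^{k^2-1}+O(L^{k^2-2})$ as $L\to\infty$. When $k\le4$ the middle error may be replaced by $x^{3/2}(\log x)^{O(1)}$.
\end{theorem}

For $k\le4$ the whole error is $\ll x^\epsilon(Q^{3/2}x^{1/2}+x^{3/2})$, as for the ordinary divisor function. The same is true for every $k$ on the generalised Lindel\"of hypothesis. Unconditionally, the saving $4/(6k-3)$ of \cite{parry} becomes $3/(k+2)$ for $k\ge4$. The zero-free half-plane $\Re s>7/8$ of the preprint \cite{openai} gives \eqref{lind} for every $\theta>7/8$, and so an asymptotic for $Q\ge x^{7/8+\epsilon}$ whatever $k$ is.

The function $\gamma_k$ changes shape at $c=2$, so one polynomial cannot be expected to serve below $Q=\sqrt x$. Our main result passes this point and covers every $c\in[1,k)$.

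\begin{theorem}\label{t2}
Let $k=3$ or $k=4$. For $x^{1/k+\epsilon}\le Q\le x$ and $c=\log x/\log Q$,
\[ V(x,Q)=a_k\gamma_k(c)\,xQ(\log Q)^{k^2-1}+O_\epsilon\big(xQ(\log x)^{k^2-3/2+\epsilon}\big). \]
\end{theorem}

\begin{theorem}\label{t3}
Let $k\ge5$ and assume GRH for Dirichlet $L$-functions. Then \eqref{conj} holds uniformly for $x^{1/2}\le Q\le x$ and for $x^{1/k+\epsilon}\le Q\le x^{1/(k-2)}$.
\end{theorem}

A proof of GRH has been announced \cite{alpoge}; we keep it as a hypothesis. Two things are not achieved here. For $k\ge5$ the range $2<c<k-2$ remains open, even on GRH. For $c\ge2$ we save only a power of $\log x$ when $k=3,4$, and we give no rate when $k\ge5$.

The proof of Theorem \ref{t1} uses the circle method of Goldston and Vaughan \cite{gv}, as Parry's does, but with a stronger input. A sharp cut-off brings in $L(1/2+it,\chi)$ at large heights, and for $k=4$ the hybrid large sieve then loses a factor $|t|$. We recover this factor with a large sieve for fractions. Young \cite{young} proved such an inequality with a loss of an $\epsilon$-th power. That loss is too much for Theorem \ref{t2}, and Lemma \ref{ls} reduces it to one logarithm. The proof is a positive form of the delta symbol of Duke, Friedlander and Iwaniec \cite{dfi}. Poisson summation and positivity are used in a related way for quadratic characters in \cite{quad}.

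We then reflect $c$ to $k-c$ by the functional equation, as suggested in \cite{rs}. The reflection acts on the variance as a whole, so no second main term has to be computed.

\section{-\hspace{5mm}Lemmas}

Throughout, $x$ is large and $\LL=\log x$. The letter $C$ denotes a constant depending on $k$, not always the same one. We write $A\lessapprox B$ for $A\ll\LL^CB$, and $\tf(r)$ for $(d_2(r)\log3r)^C$. A star restricts a sum to primitive characters, including the trivial one when $f=1$. A dash restricts a sum to reduced classes. We put $L_\chi(t)=L(1/2+it,\chi)$.

We begin with the large sieve for fractions.

\begin{lemma}\label{ls}
Let $F\ge2$ and $1\le H\le A$. Let $z_{a,b}$ be supported on pairs of coprime positive integers with $A\le a<2A$ and $|a-b|\le H$. Then
\[ \sum_{f\le F}\sumchi\Big|\sum_{a,b}z_{a,b}\chi(a)\overline\chi(b)\Big|^2\ll(F^2+AH)\log(FA)\,\|z\|^2,\qquad \|z\|^2=\sum_{a,b}|z_{a,b}|^2. \]
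\end{lemma}

\begin{proof}
Enlarge $F$ so that $F^2\ge AH$. After splitting the range of $a$ into $O(1)$ parts we may assume that $a=Ae^u$ with $0\le u\le\eta$, where $\eta$ is a small absolute constant. For $v=(a,b)$ put $y=A^2(b-a)/a$, so that $|y|\le F^2$. There are $O(F^2)$ pairs $v$. For two of them put
\[ n=a'b-ab'=e^{u+u'}(y-y'). \]
Then $n\ll F^2$, and $n=0$ only when $v=v'$.

\emph{Step 1: the projective line.} The set $\mathbb P^1(\mathbb Z/r\mathbb Z)$ has $\psi(r)=r\prod_{p|r}(1+1/p)$ points, and $v,v'$ give the same point exactly when $r|n$. Give this set the uniform probability measure. By the Chinese remainder theorem,
\[ K_r(v,v')=\sum_{d|r}\mu(r/d)\psi(d)1_{d|n} \]
is the kernel of the orthogonal projection onto the functions orthogonal to all those coming from proper divisors of $r$. Hence the form $\langle z,z'\rangle_r=\sum z_v\overline{z'_{v'}}K_r(v,v')$ is positive semidefinite, and $|K_r|\le\psi(r)$. Also $\psi(q)1_{q|n}=\sum_{r|q}K_r$.

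For primitive $\chi$ mod $r$, the function $\chi(v)=\chi(a)\overline\chi(b)$ is an eigenfunction of $(a:b)\mapsto(ta:b)$ with eigenvalue $\chi(t)$. For each prime $p|r$, the units $t\equiv1\ (r/p)$ fix the functions coming from $r/p$, while $\chi$ is non-trivial on these units. So the functions $\chi(v)$ lie in the range of the projection. They are mutually orthogonal with squared norm $\phi(r)/\psi(r)$, and Bessel's inequality gives
\begin{equation}\label{bessel}
\sideset{}{^*}\sum_{\chi(r)}\Big|\sum_vz_v\chi(v)\Big|^2\le\frac{\phi(r)}{\psi(r)}\langle z,z\rangle_r.
\end{equation}

\emph{Step 2: a positive weight.} Let $G(\rho)=(2\pi\rho^2-1)e^{-\pi\rho^2}$. By Poisson summation,
\[ \Theta(\rho):=\sum_{m\ge1}G(m\rho)=\frac12-\frac{2\pi}{\rho^3}\sum_{m\ge1}m^2e^{-\pi m^2/\rho^2}. \]
Use the first series for $\rho\ge1/2$ and the second for $\rho\le1/2$. They show that $\Theta>0$ and that $\Theta\gg1$ on $(0,2]$. They also show that $\Theta(\rho')\ll e^{-\rho^2}$ whenever $\rho>0$ and $\rho'$ is complex with $\Re\rho'>0$ and $|\rho'^2/\rho^2-1|\le1/4$.

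Let $\kappa$ be completely multiplicative with $\kappa(p)=1/(p+1)$, and let $w(m)=\min(1,F^3/m)$. Put
\[ c_m=\frac{\kappa(m)w(m)}{m^2},\qquad\Lambda(\rho)=\sum_{m\geq1}c_m\Theta(\rho/m). \]
Since $c_{2m}\ge c_m/24$, the tail $\sum_{m\ge\rho}c_m$ grows by a factor of at most $24$ when $\rho$ is halved. So for $\rho'$ as above
\begin{equation}\label{dom}
|\Lambda(\rho')|\ll\sum_mc_me^{-\rho^2/m^2}\ll\sum_{m\ge\rho}c_m\ll\Lambda(\rho).
\end{equation}

\emph{Step 3: the delta symbol.} Put $h(s,t)=2\pi(s^2-t^2)e^{-\pi(s^2+t^2)}$, and for $\beta>0$ put
\[ \delta_\beta(n)=\sum_{q\geq1,\ q|n}h\Big(\frac{\beta q}F,\frac n{\beta qF}\Big),\qquad \mathcal K(v,v')=\frac1F\sum_{d,m\ge1}\frac{\kappa(d)\kappa(m)w(m)}{dm}\,\delta_{d/m}(n). \]
We have $\delta_\beta(0)\ll F/\beta$, so $\mathcal K(v,v)\ll\log F$.

For $n\ne0$ we have $\delta_\beta(n)\ll d_2(|n|)$, and replacing $q$ by $|n|/q$ shows that $\delta_\beta(n)=-\delta_{1/\beta}(n)$. Thus $\mathcal K(v,v')$ would vanish if $w$ were identically $1$. It follows that $\mathcal K(v,v')\ll F^{-4}d_2(|n|)\ll F^{-2}$ for $v\ne v'$. The matrix $\mathcal K$ therefore has operator norm $\ll\log F$.

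The Fourier transform of $h(s,\cdot)$ is $G(\sqrt{s^2+\xi^2})$. With $\rho_\xi=(F^{-2}+F^2\xi^2)^{1/2}$ this gives
\[ \delta_\beta(n)=\beta F\sum_{r,j\ge1}K_r(v,v')\frac{rj}{\psi(rj)}\int_{\mathbb R}G(\beta rj\rho_\xi)e(n\xi)\,d\xi. \]
Now insert
\[ \frac{rj}{\psi(rj)}=\frac r{\psi(r)}\sum_{g|j,\ (g,r)=1}\mu(g)\kappa(g). \]
The convolution of $\kappa$ with $\mu\kappa1_{(\cdot,r)=1}$ is $\kappa$ restricted to the divisors of $r^\infty$. So the sum over $d$ removes the M\"obius function, and
\begin{equation}\label{spec}
\mathcal K(v,v')=\sum_rK_r(v,v')\int_{\mathbb R}\lambda_r(\xi)e(n\xi)\,d\xi,\qquad\lambda_r(\xi)=\frac r{\psi(r)}\sum_{d|r^\infty}\kappa(d)\Lambda(dr\rho_\xi)>0.
\end{equation}
All of this converges absolutely, because $\sum_rr\int e^{-(\beta r\rho_\xi)^2}d\xi\ll\beta^{-2}$ and $\sum_m\kappa(m)w(m)<\infty$.

\emph{Step 4: separating the variables.} Let $z^\xi$ have entries $z_ve(y\xi)$. Let $\mathcal N<\infty$ be the norm of the positive semidefinite form
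\[ \mathcal Q(z)=\sum_r\int_{\mathbb R}\lambda_r(\xi)\langle z^\xi,z^\xi\rangle_r\,d\xi. \]
By \eqref{dom} we have $\lambda_r(\xi e^{-s})\ll\lambda_r(\xi)$ for complex $|s|\le1/10$. Hence $\lambda_r(\xi e^{-s})=\sum_j\lambda_{r,j}(\xi)s^j$ with $\lambda_{r,j}\ll10^j\lambda_r$. Replacing $\xi$ by $\xi e^{-u-u'}$ in \eqref{spec} gives
\[ \sum_{v,v'}z_v\overline{z_{v'}}e^{u+u'}\mathcal K(v,v')=\sum_{j\ge0}\sum_{i=0}^j\binom ji\sum_r\int_{\mathbb R}\lambda_{r,j}(\xi)\langle u^iz^\xi,u^{j-i}z^\xi\rangle_r\,d\xi. \]
The left side is $\ll\|z\|^2\log F$, and the term $j=0$ is $\mathcal Q(z)$. By Cauchy-Schwarz the $j$-th term is $\ll(20\eta)^j\mathcal N\|z\|^2$. So $\mathcal N\ll\log F+\eta\mathcal N$, and $\mathcal N\ll\log F$ once $\eta$ is small enough.

For $r\le F$ and $|\xi|\le F^{-2}$ we have $\lambda_r(\xi)\gg r/\psi(r)$. Therefore \eqref{bessel} gives
\[ \int_{|\xi|\le F^{-2}}\sum_{f\le F}\sumchi\Big|\sum_vz_ve(y\xi)\chi(v)\Big|^2d\xi\ll\|z\|^2\log F. \]
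Finally write $1=e(y\xi)\sum_j(-2\pi iy\xi)^j/j!$, where $|y\xi|\le1$. Apply the last bound to each vector $(y/F^2)^jz$ and use Minkowski's inequality.
\end{proof}

We need the approximate functional equation only as a majorant. Let $\chi$ be primitive mod $f$ with $1<f\le F$. For $1\le i\le m$ let $|t_i|\le T_i$, where $T_i\ge1$. Put $N=\prod_i(FT_i)^{1/2}$ and $b(n)=\sum_{n_1\cdots n_m=n}\prod_in_i^{-it_i}$. Then
\begin{equation}\label{afe}
\prod_{i\le m}|L_\chi(t_i)|\ll\int\Big|\sum_n\frac{b(n)\chi(n)\omega(n)}{\sqrt n}\Big|\,d\mu(\omega),
\end{equation}
where $\mu$ is a measure on sequences satisfying $|\omega(n)|\le\min(1,(N/n)^2)$. It depends only on $N$ and has mass $\ll\log\log10N$.

Indeed, by the functional equation the left side of \eqref{afe} is at most
\[ \frac1\pi\Big|\int_{(2)}\prod_iL(\tfrac12+it_i+w,\chi)\,R(w)e^{w^2}\frac{dw}w\Big|. \]
Here $R(w)$ is the ratio of the gamma and conductor factors at $w$ and at $0$, and Stirling's formula gives $R(w)\ll N^{\Re w}e^{O(|w|)}$ for $0\le\Re w\le2$. Keep the terms $n>N$ on $\Re w=2$ and move the others to $\Re w=1/\log3N$. The sequences $\omega$ are constant multiples of $(N/n)^w$ restricted to these two ranges.

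The next lemma is where the factor $|t|$ is recovered.

\begin{lemma}\label{m4}
Let $F,T\ge2$, $\ell=\log FT$ and $j\in\{1,2\}$. Then
\[ \Bigg(\sum_{f\le F}\sumchi\Big(\frac1T\int_{-T}^T|L_\chi(t)|^{2j}dt\Big)^2\Bigg)^{1/2}\ll F\ell^\epsilon\Big(\ell^{j^2}+\frac{\ell^9}{\sqrt T}\Big). \]
\end{lemma}

\begin{proof}
The term $f=1$ is covered by the second and fourth moments of $\zeta$. For $f>1$ use \eqref{afe} with $N=(FT)^{j/2}$. At the cost of a factor $\ell^\epsilon$ we may replace $L_\chi(t)^j$ by $\sum d_j(n)\chi(n)\omega(n)n^{-1/2-it}$ with one fixed $\omega$.

Majorise the range of integration by $2\big(\sin(t/4T)/(t/4T)\big)^2$ and open the square. Write the two variables as $ga$ and $gb$ with $(a,b)=1$. Only $|\log(a/b)|\le1/2T$ survives, and the terms $a=b=1$ contribute $\ll\ell^{j^2}$ for each $\chi$.

For the other terms fix $g$, discard the factor $|\chi(g)|^2\le1$, and fix a dyadic range $A\le a<2A$. Then $0<|a-b|\le H=2A/T$, and the coefficient of $\chi(a)\overline\chi(b)$ is
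\[ \ll W_{g,A}\frac{d_2(a)d_2(b)}A,\qquad W_{g,A}=\frac{d_2(g)^2}g\min\Big(1,\Big(\frac N{gA}\Big)^4\Big). \]
Holowinsky's sieve bound \cite{hol}, applied to $d_2^2\le d_4$, states that
\[ \sum_{a\le2A}d_2(a)^2d_2(a+h)^2\ll d_2(|h|)A(\log2A)^{6+\epsilon}\qquad(0<|h|\le A), \]
the sum being over $a+h\geq1$. Hence $\sum_{a,b}d_2(a)^2d_2(b)^2\ll AH(\log2A)^{7+\epsilon}$. By Lemma \ref{ls} and Minkowski's inequality, the other terms contribute
\[ \ll F\sum_{g,A}W_{g,A}\Big(\frac1{\sqrt T}+\frac A{FT}\Big)(\log FA)^{4+\epsilon}\ll F\ell^\epsilon\Big(\frac{\ell^9}{\sqrt T}+\frac{\ell^4N}{FT}\Big). \]
Finally $N/FT$ is $1$ when $j=2$, and is at most $T^{-1/2}$ when $j=1$.
\end{proof}

Now we show that the variance comes from pairs of low heights lying close together.

\begin{lemma}\label{close}
Let $k\ge3$, and assume GRH if $k\ge5$. Put $T_0=\LL^{16}$ for $k=3$ and $T_0=\LL^6$ otherwise. For $x^{1/2k}\le F\le x$ write
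\[ \mathbb E=\frac1F\sum_{F<f\le2F}\frac1{\phi(f)}\sumchi,\qquad d\nu(t)=\frac{|L_\chi(t)|^k}{1+|t|}\,dt. \]
Then
\begin{align*}
&(A)\qquad\mathbb E\Big(\int_{T_0<|t|\le x^2}d\nu\Big)^2\ll\LL^{k^2-2+\epsilon},\\
&(B)\qquad\mathbb E\Big(\int_{|t|\le T_0}d\nu\Big)^2\ll\LL^{k^2-1+\epsilon},\\
&(C)\qquad\mathbb E\iint_{|t_1|,|t_2|\le T_0}\min(1,|t_1-t_2|)\,d\nu(t_1)\,d\nu(t_2)\ll\LL^{k^2-2+\epsilon}.
\end{align*}
For $k\ge5$ these hold with $\epsilon=0$.
\end{lemma}

\begin{proof}
Write $\tau=t_1-t_2$. Suppose first that $k\ge5$. On GRH, Szab\'o \cite[Theorem 1]{szabo} proves that for $|t_1|,|t_2|\le f^{O(1)}$
\[ \sumchi|L_\chi(t_1)L_\chi(t_2)|^k\ll\phi(f)\big(g(|\tau|)\log f\big)^{k^2/2}. \]
Here $g(\tau)=\min(\log f,1/\tau)$ for $\tau\le10$, and $g(\tau)=\log\log\tau$ for the larger $\tau$ in this range. The region $|\tau|>10$ contributes $\ll\LL^{k^2/2+3}\le\LL^{k^2-2}$ to each claim. The region $|\tau|\le10$ contributes $\LL^{k^2-1}/T_0$, $\LL^{k^2-1}$ and $\LL^{k^2-2}$ respectively.

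Now let $k\le4$, and note that $1/\phi(f)\ll\LL^\epsilon/F$.

\textbf{(A)} Split into $O(\LL)$ dyadic ranges $|t|\asymp T$ and use Minkowski's inequality. For $k=4$, Lemma \ref{m4} gives $\LL^\epsilon(\LL^5+\LL^9T_0^{-1/2})^2\ll\LL^{12+\epsilon}$. For $k=3$ use $(\int|L_\chi|^3)^2\le\int|L_\chi|^2\int|L_\chi|^4$, Cauchy-Schwarz and both cases of Lemma \ref{m4}. Each dyadic range then has mean square $\ll\LL^{5+\epsilon}$, and the total is $\ll\LL^{7+\epsilon}$.

\textbf{(B), (C)} There are $O(\LL^\epsilon)$ dyadic blocks $1+|t_i|\asymp T_i$, and we may suppose that $T_2\le T_1$. Fix $\tau$ and apply \eqref{afe} to $L_\chi(t_1)^jL_\chi(t_2)^{j'}$. Then integrate over $t_2$ using Gallagher's inequality \cite{gal},
\[ \sum_{f\le F}\sumchi\int_{-T}^T\Big|\sum_na_n\chi(n)n^{-it}\Big|^2dt\ll\sum_n(F^2T+n)|a_n|^2. \]
Put $Z(\tau)=|\zeta(1+1/\LL+i\tau)|$. An Euler product gives
\[ \sum_n\frac{|b(n)|^2}{n^{1+1/\LL}}\ll\LL^{j^2+j'^2}Z(\tau)^{2jj'}. \]
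So, with weight $1$ for (B) and weight $\min(1,|\tau|)$ for (C), the block contributes
\[ \ll\LL^{j^2+j'^2+\epsilon}\,\frac{F^2T_2+N}{F^2T_1T_2}\int_{|\tau|\ll T_1}Z(\tau)^{2jj'}\cdot(\text{weight})\,d\tau. \]
We have $Z(\tau)\ll\min(\LL,1/|\tau|)$ for $|\tau|\le1$, and $Z(\tau)\ll\LL^\epsilon$ for $1\le|\tau|\ll T_0$.

For $k=4$ take $j=j'=2$, so that $N\ll F^2T_1T_2$. We get $\LL^{8+\epsilon}(\LL^7+T_0)$ for (B) and $\LL^{8+\epsilon}(\LL^6+T_0)$ for (C). For $k=3$ use $|ab|^3\le|a^2b|^2+|ab^2|^2$, so that $\{j,j'\}=\{1,2\}$ and $N\ll F^2$. We get $\LL^{8+\epsilon}$ for (B) and $\LL^{7+\epsilon}$ for (C).
\end{proof}

Next we express the variance through characters. For $d,l\ge1$ and primitive $\chi$ mod $f$, write
\[ D(s)=\sum_{(n,l)=1}\frac{d_k(dn)\chi(n)}{(dn)^s}=d^{-s}P_{d,l}(s,\chi)L(s,\chi)^k. \]
The function $P_{d,l}$ is a product of local factors over $p|dl$. Since $d_k(p^{i+j})\le d_k(p^i)d_k(p^j)$, both $P_{d,l}$ and its derivative are $\ll\tf(dl)$ for $\Re s\ge1/2$. Put
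\[ E_{d,l}(y,\chi)=\sum_{\substack{dn\le y\\ (n,l)=1}}d_k(dn)\chi(n)-\Res_{s=1}\frac{D(s)y^s}s. \]
Sort the classes $a$ mod $q$ by $d=(a,q)$, and sort the characters mod $q/d$ by their conductor. Orthogonality gives
\begin{equation}\label{mult}
V(y,Q)=\sum_{dlf\le Q}\frac1{\phi(lf)}\sumchi|E_{d,l}(y,\chi)|^2.
\end{equation}

There is also an additive form. With $c_r$ denoting Ramanujan's sum, put
\[ g_r(t)=\Res_{s=1}\ \frac{t^{s-1}}{\phi(r)}\sum_n\frac{d_k(n)c_r(n)}{n^s},\qquad M_r(y)=\int_0^yg_r(t)\,dt. \]
The local factors in \eqref{local} below show that $g_r$ is a polynomial in $\log t$ of degree at most $k-1$, with coefficients $\ll\tf(r)/r$. For $(a,r)=1$ let
\[ S_y(\alpha)=\sum_{n\le y}d_k(n)e(n\alpha),\qquad\Delta_y(a/r)=S_y(a/r)-M_r(y). \]
The main term $f_y(q,a)$ depends on $a$ only through $(a,q)$, so Parseval's identity gives
\begin{equation}\label{add}
V(y,Q)=\sum_{q\le Q}\frac1q\sum_{r|q}\suma|\Delta_y(a/r)|^2.
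\end{equation}

From now on let $X=x^{1/2}$ for $k\le4$, and let $X=x^{\theta+\epsilon}$ for $k\ge5$, with $\epsilon$ small.

\begin{lemma}\label{upper}
For $T\ge1$ and $1/2\le\sigma<1$ put
\[ E^T_{d,l}(y,\chi)=\frac1{2\pi i}\int_{(\sigma)}D(s)y^se^{s^2/T^2}\frac{ds}s. \]
Then for $1\le y,d,l,F,R,Q\le x$
\begin{align*}
&(A)\qquad\sum_{f\le F}\sumchi|E_{d,l}(y,\chi)-E^T_{d,l}(y,\chi)|^2\ll x^\epsilon\Big(F^2+\frac xT\Big)\Big(1+\frac xT\Big),\\
&(B)\qquad\sum_{r\le R}\suma|\Delta_y(a/r)|^2\lessapprox\min(R^2X^2,\ xR^2+x^2),\\
&(C)\qquad V(x,Q)\lessapprox xQ+xX.
\end{align*}
Claim (B) also holds for $0<y<1$.
\end{lemma}

\begin{proof}
\textbf{(A)} Mellin inversion gives
\[ E^T_{d,l}(y,\chi)=\frac1{2\sqrt\pi}\int_{\mathbb R}E_{d,l}(ye^{u/T},\chi)e^{-u^2/4}du. \]
For fixed $u$, the difference between the values at $y$ and at $ye^{u/T}$ is a character sum over an interval of length at most $xe^{|u|}/T$. When $f=1$ there is also a change in the residue, of size $\ll x^{1+\epsilon}e^{2|u|}/T$. Apply the ordinary large sieve and integrate over $u$.

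\textbf{(B)} The case $y<1$ is trivial. The second bound is the additive large sieve, and it implies the first when $R\ge x/X$. For $F\le x/X$ we claim that
\begin{equation}\label{claim}
\sum_{f\le F}\sumchi|E_{d,l}(y,\chi)|^2\lessapprox\tf(dl)F^2X^2.
\end{equation}
For $k\le4$ take $T=x$ and $\sigma=1/2$, and use (A), Lemma \ref{m4} and $|L_\chi|^k\le1+|L_\chi|^4$. Under \eqref{lind} take $T=x$ and $\sigma=\theta$.

In the remaining case $k\ge5$ and $\theta=(k-1)/(k+2)$. Take $T=x^{1-\theta}/F$ and $\sigma=1/2$. The error in (A) is then $\ll F^2x^{2\theta+\epsilon}$. Petrow and Young \cite{py} prove that $L_\chi(t)\ll(f(1+|t|))^{1/6+\epsilon}$ for all $\chi$. With Lemma \ref{m4} this bounds the contribution of $E^T_{d,l}$ by
\[ x^{1+\epsilon}F^2(FT)^{(k-4)/3}=F^2x^{2\theta+\epsilon}. \]
This proves \eqref{claim}. Summing dyadically over $f\le R/dl$ in \eqref{mult} gives $V(y,R)\lessapprox RX^2$ for $R\le x/X$. By \eqref{add}, the left side of (B) is at most $RV(y,R)$.

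\textbf{(C)} By \eqref{add} and (B), $V(x,Q)\lessapprox\max_{R\le Q}\min(RX^2,\ xR+x^2/R)$.
\end{proof}

The last lemma evaluates the main term produced by the circle method. Put
\[ C_r(h)=\int_0^{x-h}g_r(t)g_r(t+h)\,dt\quad(0\le h\le x),\qquad C_r(h)=0\quad(h>x), \]
and
\[ B(Q)=\sum_{r\ge1}\phi(r)\sum_{u\geq1,\ r|u}\frac1u\int_{uQ}^\infty C_r(h)\,dh. \]
Call a quantity \emph{linear} if it has the form $c_1(x)+c_2(x)\log Q$, with $c_1$ and $c_2$ independent of $Q$.

\begin{lemma}\label{main}
There is a polynomial $P_1$ of degree at most $k^2-1$ such that for $1\le Q\le x$
\[ B(Q)=(\text{linear})+xQP_1(\log x,\log Q)+O\big(Q^2(x/Q)^{\mathfrak c}\LL^{2k-2}\big). \]
For $1<c<2$ we have, as $L\to\infty$,
\begin{equation}\label{lead}
-2P_1(cL,L)=a_k\Big(\gamma_k(c)-\frac{c^{k^2-1}}{(k^2-1)!}\Big)L^{k^2-1}+O(L^{k^2-2}).
\end{equation}
\end{lemma}

\begin{proof}
By Mellin inversion,
\[ B(Q)=\frac{xQ}{2\pi i}\int_{(2)}\Phi(z)\Big(\frac xQ\Big)^zdz, \]
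where
\[ \Phi(z)=\frac{\zeta(z)}{z-1}\sum_r\frac{\phi(r)}{r^z}\iint_{0<t<t'<1}g_r(xt)g_r(xt')(t'-t)^{z-1}dt\,dt'. \]
This is a polynomial in $\log x$ of degree at most $2k-2$, whose coefficients are functions of $z$ alone.

To continue $\Phi$ we introduce small distinct shifts $\alpha_1,\dots,\alpha_k$. Replace $d_k$ by the coefficients $d_\alpha$ of $\prod_i\zeta(s-\alpha_i)$. The series defining $g_r$ becomes $\prod_i\zeta(s-\alpha_i)$ times a multiplicative function of $r$, whose value at $p^\nu$, $\nu\ge1$, is
\begin{equation}\label{local}
\prod_i(1-p^{\alpha_i-s})\Big(\sum_{m\ge\nu}\frac{d_\alpha(p^m)}{p^{ms}}-\frac{d_\alpha(p^{\nu-1})}{(p-1)p^{(\nu-1)s}}\Big).
\end{equation}
Below, $i'$ runs over the indices other than $i$, and $j'$ over those other than $j$. Let $b_i$ be the coefficients of $\prod_{i'}\zeta(s+\alpha_i-\alpha_{i'})$. Then $d_\alpha(p^m)p^{-m\alpha_i}=\sum_{l\le m}b_i(p^l)$, so at $s=1+\alpha_i$ the factor \eqref{local} equals
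\[ G_i(p^\nu)=\prod_{i'}(1-p^{\alpha_{i'}-\alpha_i-1})\sum_{l\ge\nu}\frac{b_i(p^l)}{p^l}. \]
Summing the residues near $s=1$, we see that $g_r(t)$ becomes
\[ \sum_it^{\alpha_i}Z_iG_i(r),\qquad Z_i=\prod_{i'}\zeta(1+\alpha_i-\alpha_{i'}). \]
This is holomorphic in $\alpha$ near $0$, since it is a contour integral around $s=1$.

Use shifts $\beta_j$ in the second copy of $g_r$, and mark the corresponding quantities with a tilde. Then $\Phi$ becomes
\[ \Phi_{\alpha,\beta}(z)=\sum_{i,j}Z_i\tilde Z_jx^{\alpha_i+\beta_j}\frac{\zeta(z)\Gamma(z-1)\Gamma(1+\alpha_i)}{\Gamma(1+\alpha_i+z)(1+\alpha_i+\beta_j+z)}\sum_r\frac{\phi(r)G_i(r)\tilde G_j(r)}{r^z}. \]
Comparing Euler factors shows that the sum over $r$ is
\[ A_{ij}(z)\prod_{i',j'}\zeta(1+z+\alpha_i+\beta_j-\alpha_{i'}-\beta_{j'}). \]
For sufficiently small shifts, $A_{ij}$ is holomorphic and bounded in all its variables when $\Re z\ge\mathfrak c-1$. At zero shifts $b_i=d_{k-1}$, and
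\[ \sum_{\nu\ge0}\phi(p^\nu)\Big(\sum_{l\ge\nu}\frac{d_{k-1}(p^l)}{p^l}\Big)^2=\sum_{l,l'}\frac{d_{k-1}(p^l)d_{k-1}(p^{l'})}{p^{\max(l,l')}}=\Big(1-\frac1p\Big)\sum_m\frac{d_k(p^m)^2}{p^m}. \]
Since $(k-1)^2+2(k-1)+1=k^2$, it follows that $A_{ij}(0)=a_k$ at zero shifts.

For any small $\delta>0$, $\Phi$ is the mean of $\Phi_{\alpha,\beta}$ over the torus $|\alpha_i|=|\beta_i|=i\delta$. This continues $\Phi$ to $\Re z\ge\mathfrak c-1$. Its only singularities there are a pole of order at most $2$ at $z=1$ and a pole at $z=0$. Taking $\delta\asymp|z|$ shows that the latter has finite order.

Now take $\delta=1/\LL$, so that $Z_i\tilde Z_jx^{\alpha_i+\beta_j}\ll\LL^{2k-2}$. On $z=\mathfrak c-1+it$, the function $\Phi_{\alpha,\beta}$ is bounded by $\LL^{2k-2}(1+|t|)^{-3/2-\mathfrak c+\epsilon}$ times a sum of products of $(k-1)^2$ values of $\zeta$ near $\mathfrak c+it$. This is integrable under \eqref{lind}, and for $k=2$. Otherwise use the fourth moment and the bound $\zeta(\sigma+it)\ll|t|^{(1-\sigma)/3+\epsilon}$. The integral converges because
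\[ 1+\frac{((k-1)^2-4)(1-\mathfrak c)}3<\frac32+\mathfrak c, \]
which is our condition on $\mathfrak c$. The same mean values let us move the contour to this line. The pole at $z=1$ gives a linear term, and the residue at $z=0$ defines the polynomial $P_1$.

It remains to prove \eqref{lead}, which also gives the degree of $P_1$. Put $Q=e^L$, $x=e^{cL}$, $\delta=1/L$, $\alpha=a/L$ and $\beta=b/L$. Compute the residue on the circle $|z|=5k/L$, where $-2\zeta(z)\Gamma(z-1)=-z^{-1}(1+O(1/L))$. Write $w_{ij}=w-a_i-b_j$ and substitute $Lz=w_{ij}$ in the $(i,j)$ term. We find that $-2P_1(cL,L)$ is $O(L^{k^2-2})$ plus $a_kL^{k^2-1}$ times the mean over the torus of
\begin{equation}\label{swap}
-\frac1{2\pi i}\oint\sum_{i,j}\frac{e^{cw-w_{ij}}\,dw}{w_{ij}\prod_{i'}(a_i-a_{i'})\prod_{j'}(b_j-b_{j'})\prod_{i',j'}w_{i'j'}},
\end{equation}
where the contour encloses all the poles.

To recognise this, let $\mathcal V$ denote the Vandermonde determinant and put
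\[ \gamma_{a,b}(c)=\frac1{k!}\int_{[0,1]^k}\delta(c-u_1-\dots-u_k)\frac{\det(e^{a_iu_l})\det(e^{b_ju_l})}{\mathcal V(a)\mathcal V(b)}\,d\mathbf u. \]
This is entire in $a$ and $b$, and $\gamma_{0,0}=\gamma_k$. By Andr\'eief's identity, its Laplace transform in $c$ is
\[ \frac1{\mathcal V(a)\mathcal V(b)}\det\Big(\frac{1-e^{-w_{ij}}}{w_{ij}}\Big). \]
Expand the determinant according to the number of exponentials. Terms with two or more of them do not contribute to the inverse transform when $c<2$. Cauchy's formula $\det(1/w_{ij})=\mathcal V(a)\mathcal V(b)/\prod w_{ij}$, applied to the minors, shows that the terms with one exponential give exactly \eqref{swap}. The term with none is $\prod w_{ij}^{-1}$, which at $a=b=0$ gives $c^{k^2-1}/(k^2-1)!$. Taking the mean over the torus proves \eqref{lead}.
\end{proof}

\section{-\hspace{5mm}Proof of Theorem \ref{t1}}

By Lemma \ref{upper} (C) we may assume that $Q\ge\sqrt x$. Call a quantity \emph{negligible} if it is $\lessapprox xX$.

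In \eqref{add} write $|\Delta_x|^2=|S_x|^2-M_r(x)^2-2M_r(x)\Re\Delta_x$. By Cauchy-Schwarz and Lemma \ref{upper} (B), the last term contributes
\[ \lessapprox\max_R\frac x{R^2}\cdot R\cdot RX, \]
which is negligible. The second term contributes
\[ -\sum_r\frac{\phi(r)M_r(x)^2}r\sum_{m\le Q/r}\frac1m. \]
For every $r$, the inner sum differs from $\log(Q/r)$ plus Euler's constant by $O(\min(r/Q,\log2r))$. So this contribution is linear, up to an error $\lessapprox x^2/Q$.

The first term gives $\sum_{q\le Q}\sum_{m\equiv n(q)}d_k(m)d_k(n)$ over $m,n\le x$, and the moduli $q\le\sqrt x$ contribute a function of $x$ alone. Hence
\begin{equation}\label{open}
V(x,Q)=Q\sum_{n\le x}d_k(n)^2+2\mathfrak I+(\text{linear})+(\text{negligible}),
\end{equation}
where
\[ \mathfrak I=\int_0^1\mathcal F(\alpha)|S_x(\alpha)|^2d\alpha,\qquad\mathcal F(\alpha)=\sum_{u\le\sqrt x}\ \sum_{\sqrt x<v\le\min(Q,x/u)}e(uv\alpha). \]

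We now follow \cite{gv}. Let $Y=2X$ and write $\alpha=a/r+\beta$, with $(a,r)=1$, $r\le Y$ and $|\beta|\le1/rY$. If $r\nmid u$ then $\|u\alpha\|\ge\frac12\|ua/r\|$, so such $u$ contribute $\lessapprox Y$ to $\mathcal F(\alpha)$. The terms with $r|u$ give a function $\mathcal F_r(\beta)$. It satisfies
\[ \mathcal F_r(\beta)\lessapprox\frac x{r(1+x|\beta|)}\quad\Big(|\beta|\le\frac1{rY}\Big),\qquad\mathcal F_r(\beta)\lessapprox\frac xr\quad(\beta\in\mathbb R). \]
The arcs with $r\le x/Y$ are disjoint, and outside them $\mathcal F(\alpha)\lessapprox Y$. Since $\int_0^1|S_x|^2\lessapprox x$, we have
\[ \mathfrak I=\sum_{r\le x/Y}\suma\int_{|\beta|\le1/rY}\mathcal F_r(\beta)|S_x(a/r+\beta)|^2d\beta+(\text{negligible}). \]

By partial summation $S_x(a/r+\beta)=I_r(\beta)+J$, where
\[ I_r(\beta)=\int_0^xg_r(t)e(t\beta)\,dt,\qquad J=e(x\beta)\Delta_x(a/r)-2\pi i\beta\int_0^x\Delta_y(a/r)e(y\beta)\,dy. \]
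Integration by parts gives
\[ I_r(\beta)\lessapprox\frac{\tf(r)\,x\log^{k}(2+|\beta|)}{r(1+x|\beta|)}. \]
Consider a dyadic block $r\asymp R$, $1+x|\beta|\asymp T$, where necessarily $RT\ll x/Y$. Sum over $r$ and $a$ and integrate over $\beta$ in this block. Plancherel's theorem and Lemma \ref{upper} (B) give
\[ \sum\int|J|^2\lessapprox\frac{(RTX)^2}x,\qquad\text{while}\qquad\sum\int|I_r|^2\lessapprox x. \]
On the block $\mathcal F_r\lessapprox x/RT$. So the terms involving $J$ contribute $\lessapprox RTX^2+xX$, which is negligible.

In the term $|I_r|^2$ we extend the integral to $\mathbb R$ and the sum to all $r$. The cost is
\[ \lessapprox\sum_{r\le x/Y}\frac{\tf(r)xY}r+\sum_{r>x/Y}\frac{\tf(r)x^2}{r^2}, \]
which is again negligible. As $\int_{\mathbb R}e(h\beta)|I_r(\beta)|^2d\beta=C_r(h)$, we are left with
\[ \sum_r\phi(r)\sum_{\substack{u\le\sqrt x\\ r|u}}\ \sum_{\sqrt x<v\le Q}C_r(uv). \]
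The total variation of $C_r$ on $[1,\infty)$ is $\lessapprox x\tf(r)/r^2$. So replacing the sum over $v$ by an integral costs $\lessapprox x^{3/2}$, and
\[ \mathfrak I=B(\sqrt x)-B(Q)+(\text{negligible}). \]

Put $P=P_0-2P_1$. By \eqref{square}, \eqref{open} and Lemma \ref{main},
\[ V(x,Q)=xQP(\log x,\log Q)+c_1(x)+c_2(x)\log(Q/\sqrt x)+O\big(Q^2(x/Q)^{\mathfrak c}\LL^{2k-2}+Qx^{1-\mathfrak d+\epsilon}+xX\LL^C\big). \]
At $Q=\sqrt x$ and at $Q=2\sqrt x$, Lemma \ref{upper} (C) shows that every term not involving $c_1$ or $c_2$ is negligible. Hence $c_1(x)$ and $c_2(x)$ are negligible. This proves the formula. The statement about $P(cL,L)$ follows from \eqref{lead}, the endpoints by continuity. \qed

\section{-\hspace{5mm}Proof of Theorems \ref{t2} and \ref{t3}}

Fix $x$ and $Q$ as in either theorem. Let $T_0$ and $\nu$ be as in Lemma \ref{close}. With $s=1/2+it$ put
\[ h(t)=\frac{P_{d,l}(s,\chi)\,d^{-it}e^{s^2/x^2}}{2\pi s}, \]
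so that $h(t)$ and $h'(t)$ are $\ll\tf(dl)/(1+|t|)$ for $|t|\le T_0$. For real $\lambda$ define
\[ \Psi(\lambda)=\sum_{\substack{dlf\le Q\\ f>\sqrt Q}}\frac1{d\,\phi(lf)}\sumchi\Big|\int_{-T_0}^{T_0}L_\chi(t)^kh(t)e^{i\lambda t}dt\Big|^2. \]
Each time we apply Lemma \ref{close} to such a sum, we use $\phi(lf)\ge\phi(l)\phi(f)$ and
\[ \sum_{d,l}\frac{\tf(dl)}{d\,\phi(l)}\sum_{\substack{F\le Q/dl\\ F\text{ dyadic}}}F\log\frac{2Q}F\ll Q. \]
In particular, part (B) gives $\Psi(\lambda)\ll Q\LL^{k^2-1+\epsilon}$.

\emph{Comparison with the variance.} Fix $\delta>0$ and let $x^\delta\le y\le x$. We make four changes in \eqref{mult}. For each we bound the weighted sum of the squares of what is discarded.
\begin{itemize}
\item Replace $E_{d,l}$ by $E^x_{d,l}$, taken on $\sigma=1/2$. By Lemma \ref{upper} (A) the cost is $\ll Qx^\epsilon$.
\item Discard the conductors $f\le\sqrt Q$. The cost is $\ll y\sqrt Q\,x^\epsilon$, by Lemma \ref{m4} when $k\le4$, and by the Lindel\"of bound which follows from GRH when $k\ge5$.
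\item Discard $|t|>x^2$. The Gaussian factor makes the cost $O(1)$.
\item Discard $T_0<|t|\le x^2$. By Lemma \ref{close} (A) the cost is $\ll yQ\LL^{k^2-2+\epsilon}$.
\end{itemize}
What remains is $y\Psi(\log y)$. By Cauchy-Schwarz,
\begin{equation}\label{model}
\frac{V(y,Q)}y=\Psi(\log y)+O\big(Q\LL^{k^2-3/2+\epsilon}\big).
\end{equation}

\emph{Continuity.} Open the square in $\Psi$ and write $\tau=t_1-t_2$. The integrand is
\begin{equation}\label{integrand}
L_\chi(t_1)^k\,\overline{L_\chi(t_2)}^{\,k}\,h(t_1)\overline{h(t_2)}\,e^{i\lambda\tau}.
\end{equation}
Since $e^{i\lambda\tau}-e^{i\lambda'\tau}\ll(1+|\lambda-\lambda'|)\min(1,|\tau|)$, Lemma \ref{close} (C) gives
\begin{equation}\label{lip}
\Psi(\lambda)-\Psi(\lambda')\ll(1+|\lambda-\lambda'|)\,Q\LL^{k^2-2+\epsilon},
\end{equation}
and we may take $\epsilon=0$ when $k\ge5$.

\emph{Reflection.} The functional equation reads
\[ L_\chi(t)=\varepsilon_\chi f^{-it}e^{-i\vartheta(t)}\overline{L_\chi(t)}, \]
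where $|\varepsilon_\chi|=1$ and $\vartheta$ is real with $\vartheta'(t)\ll\log(2+|t|)$. The root numbers cancel in \eqref{integrand}, which therefore equals
\[ \overline{L_\chi(t_1)}^{\,k}L_\chi(t_2)^k\,h(t_1)\overline{h(t_2)}\,e^{i(\lambda-k\log f)\tau}e^{-ik(\vartheta(t_1)-\vartheta(t_2))}. \]
Replace the last factor by $1$, replace $\log f$ by $\log Q$, and replace $h(t_1)\overline{h(t_2)}$ by its complex conjugate. The error is
\[ \ll\tf(dl)\log(2Q/f)(\log T_0)\min(1,|\tau|)\,d\nu(t_1)\,d\nu(t_2). \]
The new integrand is the complex conjugate of \eqref{integrand} with $\lambda$ replaced by $k\log Q-\lambda$. Since $\Psi$ is real, Lemma \ref{close} (C) gives
\begin{equation}\label{refl}
\Psi(\lambda)=\Psi(k\log Q-\lambda)+O\big(Q\LL^{k^2-2+\epsilon}\big).
\end{equation}

\emph{Conclusion.} Put $y_0=\min(x,Q^k/x)$. In both theorems $y_0\le Q^2$, and $y_0$ exceeds a fixed positive power of $x$. For $k\le4$ let $U=\LL^A$ with $A$ large. For $k\ge5$ let $U=x^\eta$ with $\eta>0$ small. Choose $y\in[y_0/U^2,\ y_0/U]$ outside the open interval $(Q/U,Q)$, and put $c'=\log y/\log Q$. We claim that
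\begin{equation}\label{aty}
\frac{V(y,Q)}y=a_k\gamma_k(c')\,Q(\log Q)^{k^2-1}+O\big(Q\LL^{k^2-2}\big).
\end{equation}

If $y\ge Q$ this follows from Theorem \ref{t1}, because $y\le Q^2/U$. When $k\ge5$ we use that theorem with $\theta=1/2$, as GRH permits.

If $y\le Q/U$, insert $|\Delta_y|^2=|S_y|^2-2M_r(y)\Re S_y+M_r(y)^2$ into \eqref{add}. No two distinct $m,n\le y$ are congruent to more than $d_2(|m-n|)$ moduli, and $\sum_{n\le y}d_k(n)c_r(n)\lessapprox y\tf(r)$. Hence
\[ V(y,Q)=Q\sum_{n\le y}d_k(n)^2+O(y^2\LL^C). \]
Now \eqref{aty} follows from \eqref{square} and the value of $\gamma_k$ on $[0,1]$.

Apply \eqref{model} at $x$. If $y_0\ne x$, use \eqref{refl} to pass from $\log x$ to $\log y_0$. Then use \eqref{lip} to pass to $\log y$, and apply \eqref{model} and \eqref{aty} at $y$. Since $\gamma_k$ is Lipschitz and $\gamma_k(c)=\gamma_k(k-c)$, we obtain
\[ \frac{V(x,Q)}{xQ}=a_k\gamma_k(c)(\log Q)^{k^2-1}+O\big(\LL^{k^2-3/2+\epsilon}\big)+O\big(\LL^{k^2-2+\epsilon}\log U\big). \]
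For $k\le4$ we have $\log U\ll\log\LL$, and this is Theorem \ref{t2}.

For $k\ge5$ the last error comes with $\epsilon=0$, so it is $O(\eta\LL^{k^2-1})$ with a constant independent of $\eta$. In the ranges of Theorem \ref{t3}, $\gamma_k(c)$ is bounded away from zero. Letting $x\to\infty$ and then $\eta\to0$ completes the proof. \qed

\end{document}
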